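# The complexity of multistage stochastic linear programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the computational complexity of multistage stochastic linear programming with stagewise independent noise. Exact solution is EXPTIME-complete, even with 23 variables and one fair coin per stage, so it provably admits no polynomial-time algorithm. Approximate solution is PSPACE-complete, both in fixed dimension at high accuracy and in arbitrary dimension at constant accuracy. This proves a conjecture of Dyer and Stougie. We also determine the sample complexity of the black-box problem with dependent noise. For a fixed number $T$ of random stages, dimension $d$ and accuracy $\varepsilon$, it is $d^T/\varepsilon^2$ up to logarithmic factors. The classical bound is $(d/\varepsilon^2)^T$.

## 1. Introduction

### 1.1 The problem

A multistage stochastic linear program (MSLP) is

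$$
\mathrm{val}=\min\ \mathbb E\sum_{t=0}^T c_t(\xi_t)\cdot x_t
\quad\text{subject to}\quad
A_t(\xi_t)x_t+B_t(\xi_t)x_{t-1}\le b_t(\xi_t),
$$

where $x_t$ is a function of $\xi_1,\dots,\xi_t$. Stage 0 is deterministic and has no $B$-term. Except in the black-box model below, the $\xi_t$ are independent and finitely supported, and the input lists the rational data and probabilities of every stage.

An instance is *regular* if its constraints include bounds on all variables and it has relatively complete recourse. The latter means that stage 0 is feasible and every feasible partial sequence of decisions can be continued, whatever the next outcome. An instance is *cost-random* if it is regular and its constraints are deterministic. A decision $x_0$ is *$\varepsilon$-optimal* if it extends to a policy of cost at most $\mathrm{val}+\varepsilon$.

### 1.2 Previous results

**Algorithms.** Forcier, Gaubert and Leclère [FGL] solve MSLP exactly in polynomial time, even for certain continuous cost distributions, when the horizon, the recourse dimensions and the numbers of constraint outcomes are fixed. In fixed dimension and with Lipschitz data, dual dynamic programming needs a number of iterations polynomial in $T$ and $1/\varepsilon$ [La, ZS, Le].

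**Hardness.** Two-stage problems with many independent random parameters are #P-hard [DS, HKW]; see [Bu] for recent refinements. Multistage inventory problems in fixed dimension are also #P-hard [H+]. Dyer and Stougie [DS] proved PSPACE-hardness for a nonstandard model in which probabilities depend on earlier decisions. They conjectured the same for the standard model. To my knowledge, #P-hardness has remained the best lower bound there.

**Sampling.** Sample average approximation uses about $(d/\varepsilon^2)^T$ scenarios [SN, Sp], and this growth in $\varepsilon$ cannot be substantially improved for that method [Re]. The exponent of $1/\varepsilon$ also grows with $T$ in dynamic stochastic approximation [LZ]. Shapiro and Nemirovski [SN] argued from the sample average bound that multistage problems are intractable even at moderate accuracy.

Şen, Hu and Kuhn [SHK] recently called for black-box methods whose exponent of $1/\varepsilon$ is independent of $T$. They obtained such methods for nested conditional expectations, covering finite-state and linear-quadratic control but not general multistage programs.

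### 1.3 New results

**Theorem 1 (exact solution).** Deciding whether $\mathrm{val}\le\tau$ is EXPTIME-complete. Moreover, for cost-random instances with at most 23 variables per stage, a bounded number of constraints per stage, and fair coins $\xi_t$:

- (a) deciding whether $\mathrm{val}\le0$ is EXPTIME-hard;
- (b) there is a family of instances of size polynomial in $T$ on which no deterministic Turing machine decides this in time $O(2^{T/3})$;
- (c) finding a point within $\ell_\infty$-distance $1/5$ of an optimal $x_0$ is EXPTIME-hard.

Thus the fixed horizon in [FGL] is necessary, without any complexity-theoretic assumption.

**Theorem 2 (approximation).** Given a regular instance and rationals $\tau$ and $\varepsilon>0$ in binary, distinguishing $\mathrm{val}\le\tau$ from $\mathrm{val}\ge\tau+\varepsilon$ is PSPACE-complete. It is PSPACE-hard for cost-random instances under either of the following restrictions:

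- (a) each stage has at most 7 variables and at most two outcomes;
- (b) $\varepsilon=1/2$, all variables lie in $[0,1]$, all entries of $A_t,B_t,b_t,c_t$ lie in $\{-1,0,1\}$, and the cost-to-go functions have polynomially bounded Lipschitz constants.

For the instances in (b), finding a $1/4$-optimal $x_0$ is also PSPACE-hard.

Part (b) turns the argument of Shapiro and Nemirovski into a hardness theorem. The resulting classification is as follows, with regular instances in the first two rows.

| Accuracy | Fixed dimension | Arbitrary dimension |
|---|---|---|
| $1/\varepsilon$, diameters and Lipschitz constants polynomial | polynomial (known) | **PSPACE-complete** |
| $\varepsilon$ in binary | **PSPACE-complete** | **PSPACE-complete** |
| exact | **EXPTIME-complete** | **EXPTIME-complete** |

The third result concerns the **black-box model**. Here $(\xi_t)$ is an arbitrary process with unknown law and histories $h_t=(\xi_1,\dots,\xi_t)$. One oracle call extends a previously generated history, possibly the empty one, by an independent draw from the conditional law of the next outcome.

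The sets $X_t\subseteq[0,1]^d$ and costs $f_t(x,y,h_t)\in\mathbb R\cup\{+\infty\}$ are known. Infinite costs encode constraints. Put $V_T=0$ and

$$
Q_t(x,h_t)=\inf_{y\in X_t}\{f_t(x,y,h_t)+V_t(y,h_t)\},\qquad
V_{t-1}(x,h_{t-1})=\mathbb E[Q_t(x,h_t)\mid h_{t-1}].
$$

As usual, we assume that the infima that occur are measurable. We normalize $0\le Q_t\le1$ and assume that each $V_t(\cdot,h_t)$ is $\Lambda$-Lipschitz in $\ell_\infty$. The task is to find, with probability at least $9/10$, an $\varepsilon$-minimizer of $f_0+V_0$ on $X_0$, where $f_0$ is known and bounded. Let $N^*$ be the least number of oracle calls that suffices for all such problems.

**Theorem 3 (sample complexity).** There are absolute constants $c,C>0$ such that, for $T\ge1$, $\Lambda\ge1$ and $0<\varepsilon\le1/80$,

$$
N^*\le\frac1{\varepsilon^2}\Big[C\,d\,\big(T+\log\tfrac1\varepsilon\big)^2\log\tfrac{T\Lambda}{\varepsilon}\Big]^T .
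$$

If $d\ge1800T^3$, then

$$
N^*\ge\frac c{\varepsilon^2}\Big(\frac d{1800T^3}\Big)^T .
$$

The lower bound holds already for polytopes $X_t$ and convex piecewise-linear costs.

So the exponent of $1/\varepsilon$ is 2 for every fixed horizon, while the factor $d^T$ is unavoidable for every algorithm. Theorem 3 counts samples only: our estimator uses a grid of size exponential in $d$. Its lower bound uses dependent noise.

### 1.4 Conventions

Our reductions use stage costs $f_t(x_{t-1},x_t,\xi_t)$ that are maxima of affine functions. To obtain an MSLP, add for each outcome $\omega$ a variable $e^\omega\ge f_t(x_{t-1},x_t,\omega)$, with sufficiently wide bounds, and charge $e^{\xi_t}$. The constraints are then deterministic.

Alternatively, if $0\le f_t\le U$, one can charge a single variable $e\in[0,U]$ subject to $e\ge f_t(x_{t-1},x_t,\omega)-U\mathbf 1_{\{\xi_t\ne\omega\}}$ for all $\omega$. Hence Theorems 1 and 2(a) also hold when only right-hand sides are random.

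We write $\mathbf 1_a$ for the point mass at $a$, and $\mathrm{TV}(\alpha,\beta)=\sum_a(\alpha(a)-\beta(a))^+$ for total variation distance. Other notation is local to each section.

## 2. Exact solution

The deterministic equivalent of an MSLP is a linear program of exponential size, so the problem is in EXPTIME.

The obstacle to proving hardness is convexity: an average of feasible trajectories is feasible, whereas an average of computations is not a computation. We overcome this by making each trajectory carry its own dual certificate.

### 2.1 A convex relation that follows a nonlinear orbit

Let $F:\mathbb R^k\to\mathbb R^k$ have coordinates

$$
F_i(v)=\max_j\,(a_{ij}\cdot v+b_{ij}),
$$

with finitely many rational pieces. Let $C\ge1$ be an integer with $\|a_{ij}\|_\infty\le C$ for all $i,j$. Put $\delta=1/(4kC)$ and

$$
Z=\{(v,p,g)\in\mathbb R^k\times\mathbb R^k\times\mathbb R:\ \|v\|_\infty\le C,\ \|p\|_\infty\le2kC,\ |g|\le2k^2C^2\}.
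$$

Let $R\subseteq Z\times Z$ consist of the pairs $z=(v,p,g)$, $z'=(v',p',g')$ for which there are $\lambda_{ij}\ge0$ with

$$
\begin{aligned}
&v'_i\ge a_{ij}\cdot v+b_{ij}\ \ \text{for all }i,j,
&&\textstyle\sum_j\lambda_{ij}=1+\delta p'_i\ \ \text{for all }i,\\
&\textstyle p=\sum_{i,j}\lambda_{ij}a_{ij},
&&\textstyle g=\delta g'+\sum_i v'_i-\sum_{i,j}\lambda_{ij}b_{ij}.
\end{aligned}\tag{1}
$$

As a projection of a rational polytope, $R$ is a rational polytope.

Fix a rational point $v^0$. A *certified path* is a sequence $z^0,\dots,z^N$, with consecutive pairs in $R$, that starts in

$$
S=\{(v,p,g)\in Z:\ v=v^0,\ g=p\cdot v^0\}
$$

and ends in $E=\{(v,p,g)\in Z:\ p=0,\ g=0\}$. Since $v^0$ is fixed, both sets are polytopes.

**Lemma 4.** Suppose that the $F$-orbit of $v^0$ stays in $[-C,C]^k$. Then certified paths of every length exist, and every certified path satisfies $v^n=F^n(v^0)$ for all $n$.

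*Proof.* Define $\Delta(z)=g-p\cdot v$. For $(z,z')\in R$, the equations in (1) give

$$
\Delta(z)-\delta\Delta(z')
=\sum_i(1+\delta p_i')v_i'-\sum_{i,j}\lambda_{ij}(a_{ij}\cdot v+b_{ij})
=\sum_{i,j}\lambda_{ij}(v_i'-a_{ij}\cdot v-b_{ij}).\tag{2}
$$

Each bracket in the last sum is at least $v_i'-F_i(v)\ge0$, and $1+\delta p_i'\in[1/2,3/2]$. Along any $R$-path, a weighted telescoping sum therefore gives

$$
\Delta(z^0)-\delta^N\Delta(z^N)\ \ge\ \frac12\sum_{n<N}\delta^n\|v^{n+1}-F(v^n)\|_1.\tag{3}
$$

On a certified path the left side is zero, so the path follows the orbit.

For existence, take the orbit and set $p^N=0$, $g^N=0$. Proceed backwards. For each $i$, put the whole weight $1+\delta p_i^{n+1}$ on an index $j$ attaining $F_i(v^n)$, and define $p^n,g^n$ by (1). Then $\|p^n\|_\infty\le\frac32kC$. By (2) and induction, $\Delta(z^n)=0$, so $|g^n|=|p^n\cdot v^n|\le2k^2C^2$. Thus every $z^n$ lies in $Z$, and $z^0\in S$. ∎

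### 2.2 Turing machines as maps with convex coordinates

**Lemma 5.** Fix a deterministic one-tape Turing machine with states $0,\dots,m$. There are a map $F$ as above with $k=3$ and a constant $C\ge 2m+1$ with the following property. From an input word one can compute in polynomial time a rational $v^0$ whose orbit stays in $[-C,C]^3$. The point $v=F^n(v^0)$ satisfies $v_1-v_3\ge2m$ if the machine is in state $m$ after $n$ steps, and $v_1-v_3\le2m-1$ otherwise.

*Proof.* We start with the standard planar simulation [KCG]. Halting configurations are regarded as fixed points. Let the tape symbols be $0,\dots,\gamma-1$, with 0 the blank, and put $\beta=2\gamma$. Encode a half-tape $w=w_1w_2\cdots$ by

$$
\langle w\rangle=\sum_{i\ge1}2w_i\beta^{-i}\in I_{w_1},\qquad I_a=[2a/\beta,(2a+1)/\beta].
$$

A configuration consists of a state $s$, a left half-tape $l$ read outwards, and a right half-tape $r$ starting at the head. Encode it by $(2s+\langle l\rangle,\langle r\rangle)$, a point of $D=[0,2m+1]\times[0,1]$.

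The closed rectangles $(2s+I_a)\times I_b$ are pairwise disjoint. Adding or removing a known first symbol is an affine operation on $\langle w\rangle$. Hence, on each rectangle, one machine step is given by a rational affine map.

Cut $D$ along all lines containing sides of these rectangles, and split each cell into two triangles. At a grid vertex lying in one of the rectangles, prescribe the value of that rectangle's affine map. At other vertices prescribe 0. Linear interpolation gives a continuous piecewise-affine map $G:D\to\mathbb R^2$ that performs one step on every encoded configuration.

For each line containing an edge of the triangulation, choose a nonzero rational affine function $\ell$ vanishing on it. Put $\psi=M\sum_\ell|\ell|$. Across each of these lines, the normal derivative of $\psi$ increases by a positive multiple of $M$. For a large integer $M$, the functions

$$
\psi_1=G_1+\psi,\qquad\psi_2=G_2+\psi,\qquad\psi_3=\psi
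$$

are therefore convex on $D$. Each is the maximum of its affine pieces, and this formula extends it to $\mathbb R^2$.

Let $\pi v=(v_1-v_3,v_2-v_3)$ and $F_i(v)=\psi_i(\pi v)$. Then $\pi F(v)=G(\pi v)$ whenever $\pi v\in D$. Take $v^0=(u^0,0)$, where $u^0$ encodes the initial configuration. The projected orbit stays in $D$, where the $\psi_i$ are bounded, so one constant $C$ works for all inputs. ∎

### 2.3 Proof of Theorem 1

Apply Lemmas 4 and 5 to a machine with accepting state $m$, so that $Z\subset\mathbb R^7$. Let $E^+=E\cap\{v_1-v_3\ge2m\}$. The machine accepts within $2^T$ steps if and only if there is an $R$-path of length $2^T$ from $S$ to $E^+$.

We test this by Savitch's midpoint recursion [Sa], letting the coin choose a half. The decision at stage $t$ is a triple $(L_t,M_t,U_t)\in Z^3$. At stage 0 we require $L_0\in S$ and $U_0\in E^+$. The cost at stage $t\ge1$ is

$$
\begin{cases}
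\|(L_t,U_t)-(L_{t-1},M_{t-1})\|_\infty&\text{if }\xi_t=0,\\
\|(L_t,U_t)-(M_{t-1},U_{t-1})\|_\infty&\text{if }\xi_t=1.
\end{cases}
$$

At stage $T$ we add the largest violation by $(L_T,U_T)$ of the inequalities defining $R$, taken to be zero if none is violated. By §1.4 this is a cost-random instance with $21+2=23$ variables per stage. The input word affects only $S$ and $T$.

Costs are nonnegative and the minimum is attained. Hence $\mathrm{val}\le0$ if and only if some policy has cost zero in every scenario. For such a policy, the $2^T$ pairs $(L_T,U_T)$, listed in lexicographic order of scenarios, concatenate to an $R$-path from $L_0$ to $U_0$. Conversely, such a path yields a zero-cost policy: always choose the midpoint of the current subpath. So $\mathrm{val}\le0$ if and only if the machine accepts within $2^T$ steps.

For (a), use a machine for an EXPTIME-complete language, with $T$ polynomial in the input length.

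For (b), the time hierarchy theorem gives a language decidable in time $O(2^n)$ but not $O(2^{0.9n})$. A one-tape machine decides it in time $O(4^n)$, so $T=2n+O(1)$ suffices. An $O(2^{T/3})$ algorithm would contradict the choice of language.

For (c), replace $E^+$ by $E$. Now $\mathrm{val}=0$, and in every optimal first decision the $v$-part of $U_0$ equals $F^{2^T}(v^0)$. An approximation within $1/5$ determines $v_1-v_3$ within $2/5$, which decides acceptance. ∎

The same construction settles the infinite-horizon feasibility problem, even without noise.

**Corollary 6.** Given a rational polytope $K\subset\mathbb R^8\times\mathbb R^8$ and a rational point $x_0$, it is undecidable whether there is an infinite sequence $x_0,x_1,\dots$ with $(x_t,x_{t+1})\in K$ for all $t$.

*Proof.* Take a universal machine whose only halting state is $m$. Let $R'$ be $R$ with the added constraint $v_1-v_3\le2m-1$.

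If the machine never halts, there are $R'$-paths of every length starting in $S$. By compactness there is an infinite one. Conversely, on an infinite $R'$-path from $S$ we have $\Delta(z^0)=0$ and $\delta^N\Delta(z^N)\to0$. By (3) the path follows the orbit, so the machine never halts.

Finally, take $x_0=(0,1)\in\mathbb R^7\times\mathbb R$, and let $K$ be the convex hull of

$$
\{((z,0),(z',0)):(z,z')\in R'\}\quad\text{and}\quad\{(x_0,(z',0)):z'\in S\}.
$$

Both sets are faces of $K$. So the first step moves to an arbitrary point of $S\times\{0\}$, and all later steps follow $R'$. ∎

By contrast, the problem is decidable when the starting point is free [KOW].

## 3. Approximation at high accuracy

### 3.1 Membership in PSPACE

We use Hoffman's bound in the following form [Sc, §10.4]. For a rational matrix $A$ there is $H\le2^{\mathrm{poly}(\mathrm{size}\,A)}$ such that, whenever $\{y:Ay\le b\}$ is nonempty, every $x$ is within $\ell_\infty$-distance $H\|(Ax-b)^+\|_\infty$ of it.

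Choose an integer $H\ge1$ of polynomial bit size that works for all the matrices $A_t(\omega)$. Take it large enough to bound the $\ell_1$-norms of all cost vectors and all rows of $(A_t\ B_t)$. Let $\mathrm{val}_h$ be the optimum when decision coordinates lie in $h\mathbb Z$ and each constraint may be violated by $Hh$.

Rounding an optimal policy gives $\mathrm{val}_h\le\mathrm{val}+(T+1)Hh$.

Conversely, repair a grid policy forwards in time. Replace each decision by a nearest one that is feasible given the repaired previous decision. Regularity ensures that one exists. The displacements satisfy $e_t\le H^2(h+e_{t-1})$ with $e_{-1}=0$, so $e_t\le(2H^2)^{t+1}h$. Therefore

$$
|\mathrm{val}_h-\mathrm{val}|\le(T+1)H(2H^2)^{T+1}h.
$$

This is less than $\varepsilon/2$ for some $h$ of polynomial bit size.

Depth-first evaluation of the Bellman recursion computes $\mathrm{val}_h$ in polynomial space. Indeed, its depth is $T+1$, grid points have polynomial size, and all finite intermediate values have a common denominator of polynomial size. ∎

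### 3.2 Proof of Theorem 2(a)

We reduce from the PSPACE-complete problem of deciding a quantified formula

$$
\Phi=\mathsf Q_1b_1\cdots\mathsf Q_nb_n\ \varphi(b),\tag{4}
$$

where $\varphi$ is a conjunction of $m$ clauses, each having at most three literals on distinct variables.

We store an assignment in two real numbers, using a deformed cube with a large planar shadow, as in [GHOT]. A *track* is a sequence $P=(a_i,q_i)_{i=0}^n$ in $[0,1]^2$ with $a_0=q_0=0$ and

$$
s_i^1:=3a_i-a_{i-1}\ge0,\qquad s_i^0:=3(1-a_i)-a_{i-1}\ge0,\qquad 9q_i=q_{i-1}+2a_{i-1}.
$$

Every partial track can be continued. Each $b\in\{0,1\}^n$ has its own track, defined by $s_i^{1-b_i}=0$ for all $i$. On that track, $s_i^{b_i}=3-2a_{i-1}\ge1$. For an arbitrary track put $\sigma_b(P)=\sum_i s_i^{1-b_i}$.

**Lemma 7.** For all tracks $P,P'$ and all $b$,

$$
\sigma_b(P')\le9^n\big(\sigma_b(P)+|a_n-a'_n|+|q_n-q'_n|\big).
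$$

*Proof.* Let $\alpha_i$ be the first coordinates of the track of $b$. For any track define $L_i=(1-2\alpha_i)a_i+\alpha_i^2-q_i$. Then $L_0=0$ and

$$
9L_i=L_{i-1}+(3-2\alpha_{i-1})\,s_i^{1-b_i}.
$$

For $b_i=0$, this follows by substituting $\alpha_i=\alpha_{i-1}/3$. The case $b_i=1$ follows because $L_i$ is invariant under $(a_i,\alpha_i)\mapsto(1-a_i,1-\alpha_i)$.

Hence $9^{-n}\sigma_b\le L_n\le\sigma_b$ on every track. Since $L_n$ is an affine function of $(a_n,q_n)$ with coefficients in $[-1,1]$, the lemma follows. ∎

The program has two phases.

*Phase 1 consists of stages $0,\dots,n$.* At stage $i$, choose the next point of a track $P$ and numbers $y_i,y_i^0,y_i^1\in[0,1]$, with $y_0=1$. For $i<n$, require

$$
y_i\le y_i^0+y_i^1\ \text{ if }\mathsf Q_{i+1}=\exists,\qquad
y_i\le\min(y_i^0,y_i^1)\ \text{ if }\mathsf Q_{i+1}=\forall.
$$

For $i\ge1$, the noise $\xi_i$ is a fair coin and the cost is $s_i^{1-\xi_i}+(y_{i-1}^{\xi_i}-y_i)^+$.

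*Phase 2 is deterministic.* Copy $(a_n,q_n,y_n)$ from stage to stage. For each clause, spend $n$ stages generating a new track $P'$. Maintain the running sum $\Sigma\in[0,9]$ of its slacks $s_i^\beta$ over the literals "$b_i=\beta$" of the clause. At the end of these $n$ stages, pay

$$
|a_n-a_n'|+|q_n-q_n'|+(y_n-\Sigma)^+.
$$

This is a cost-random instance. Including the variables of §1.4, it has $5+2$ variables per stage in Phase 1 and $6+1$ in Phase 2.

Suppose $\Phi$ is true. Use the track of $(\xi_1,\dots,\xi_n)$ everywhere. Let $y_i,y_i^0,y_i^1$ be the truth values of the current subformula and its two children. All costs vanish, so $\mathrm{val}=0$.

Suppose $\Phi$ is false, and fix any policy. A false subformula at depth $i-1$ has a false child $b_i$ with $y_{i-1}^{b_i}\ge y_{i-1}/2$. Following such children gives a scenario $b$ with $\varphi(b)$ false. If $c$ is the total cost in this scenario, then $y_n\ge2^{-n}-c$.

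For a clause violated by $b$, Lemma 7 gives $\Sigma\le\sigma_b(P')\le9^nc$. Also $y_n\le\Sigma+c$. Thus $c\ge2^{-n}/(9^n+2)$. The scenario has probability $2^{-n}$, so $\mathrm{val}\ge36^{-n}/2$. This gap has $O(n)$ bits. ∎

## 4. Approximation at constant accuracy

We prove Theorem 2(b) by embedding a variant of the Shamir–Shen interactive proof for PSPACE [Sm, Sn]. The verifier's challenges do not depend on the prover, so they can serve as the noise. We arrange that each round has only polynomially many moves, so that a distribution on moves is a short decision vector.

### 4.1 Arithmetization

Given (4), put $T=(m+n)(n+1)$. Let $\mathbb F$ be a prime field of size $q\in[32T,64T]$. On $\mathbb F[X_1,\dots,X_n]$, writing $P_{|a}$ for the substitution $X_i=a$, define

$$
\forall_iP=P_{|0}P_{|1},\qquad
\exists_iP=1-(1-P_{|0})(1-P_{|1}),\qquad
\mathsf L_iP=(1-X_i)P_{|0}+X_iP_{|1}.
$$

Start from the polynomial 1. Multiply successively by the multilinear indicator polynomials of the $m$ clauses. Then apply the quantifier operators for $i=n,\dots,1$. After each of these $m+n$ operations, apply $\mathsf L_1,\dots,\mathsf L_n$. This restores multilinearity and preserves values on Boolean points.

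Number the resulting polynomials backwards as $P_T=1,P_{T-1},\dots,P_0$. Each has degree at most 2 in each variable. The polynomial $P_0$ is the constant truth value of $\Phi$.

For every $t<T$ there are an index $i_t$, a set $I_t$ of at most three indices, and an explicit function $\Gamma_t$ such that, for all $r\in\mathbb F^n$,

$$
P_t(r)=\Gamma_t(r_{I_t},s),\qquad\text{where } s(X)=P_{t+1}(r[i_t\leftarrow X]).\tag{5}
$$

For $\forall_i$, $\exists_i$ and $\mathsf L_i$, take $i_t=i$ and $I_t=\{i\}$, and read $\Gamma_t$ from the definition. For multiplication by a clause polynomial $\chi$, let $I_t$ be the clause's variables, pick $i_t\in I_t$, and put $\Gamma_t(w,s)=\chi(w)s(w_{i_t})$.

### 4.2 The program

Let the $\xi_t$ be uniform on $\mathbb F$. Define $r^0=0$ and $r^{t+1}=r^t[i_t\leftarrow\xi_{t+1}]$.

A *move* at stage $t<T$ is a pair $(w,s)$, where $w\in\mathbb F^{I_t}$ and $s$ is a univariate polynomial of degree at most 2. There are at most $q^6$ moves. The decision at stage $t$ consists of:

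- probability vectors $u_1^t,\dots,u_n^t$ on $\mathbb F$, intended to store $r^t$, with $u_i^0=\mathbf 1_0$;
- for $t<T$, a probability vector $\mu^t$ on moves.

Let $\nu^t$ be the law of $\Gamma_t(w,s)$ under $\mu^t$, and put $\nu^T=\mathbf 1_1$. It represents the claimed value of $P_t(r^t)$. For $0\le t<T$, define penalties for reading, memory and consistency:

$$
\begin{aligned}
R_t&=\sum_{i\in I_t}\mathrm{TV}\big(\text{law of }w_i\text{ under }\mu^t,\ u_i^t\big),\\
M_t&=\mathrm{TV}(u_{i_t}^{t+1},\mathbf 1_{\xi_{t+1}})+\sum_{i\ne i_t}\mathrm{TV}(u_i^{t+1},u_i^t),\\
C_t&=\mathrm{TV}\big(\nu^{t+1},\ \text{law of }s(\xi_{t+1})\text{ under }\mu^t\big).
\end{aligned}
$$

These are paid at stage $t+1$. With $\theta=\nu^0(1)$, the objective is

$$
2\,\mathbb E\,\Pi-\theta,\qquad \Pi=\sum_{t<T}(R_t+C_t+TM_t).
$$

For a fixed outcome of the noise, each entry of each law above is a sum of distinct decision variables or a constant 0 or 1. Introduce one variable in $[0,1]$ for each positive part and each outcome. Realize the integer weights by duplicating these variables.

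The result is a cost-random instance of polynomial size with data in $\{-1,0,1\}$. Earlier decisions affect a stage only through its penalties, so the cost-to-go functions have polynomially bounded Lipschitz constants.

### 4.3 Analysis

The honest policy sets $u_i^t=\mathbf 1_{r_i^t}$ and plays the move $(r^t_{I_t},s_t^*)$, where

$$
s_t^*(X)=P_{t+1}(r^t[i_t\leftarrow X]).
$$

By (5), it has $\Pi=0$ and $\theta=P_0$. If $\Phi$ is true, it follows that $\mathrm{val}=-1$ and that every $1/4$-optimal first decision has $\theta\ge3/4$.

Now let $\Phi$ be false, and fix any policy. Define

$$
e_t=\mathrm{TV}(\nu^t,\mathbf 1_{P_t(r^t)}),\qquad
\eta_t=\sum_i\mathrm{TV}(u_i^t,\mathbf 1_{r_i^t}).
$$

Then $e_0\ge\theta$ and $e_T=0$. The triangle inequality gives $\eta_t\le\sum_{j<t}M_j$.

Moves with $w\ne r^t_{I_t}$ have $\mu^t$-mass at most $R_t+\eta_t$. By (5), a move with the correct $w$ and an incorrect claim has $s\ne s_t^*$. Hence

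$$
\mu^t\{s\ne s_t^*\}\ge e_t-R_t-\eta_t.
$$

Distinct polynomials of degree at most 2 agree in at most two points. Moreover, $\xi_{t+1}$ is independent of $(\mu^t,s_t^*)$, and $s_t^*(\xi_{t+1})=P_{t+1}(r^{t+1})$. Therefore

$$
\mathbb E[e_{t+1}+C_t]
\ \ge\ \mathbb E\,\mu^t\{s(\xi_{t+1})\ne s_t^*(\xi_{t+1})\}
\ \ge\ \mathbb E[e_t-R_t-\eta_t]-\frac2q.
$$

Summing over $t$ gives $\mathbb E\,\Pi\ge\theta-2T/q\ge\theta-1/16$. So the policy costs at least $\theta-1/8$. The honest policy costs 0. Consequently $-1/8\le\mathrm{val}\le0$, and every $1/4$-optimal first decision has $\theta\le3/8$.

Taking $\tau=-1$ completes the proof of Theorem 2. ∎

## 5. Sample complexity: the upper bound

We use multilevel Monte Carlo [He, Gi], nested over the stages as in [SW, SHK]. The objects we estimate are entire cost-to-go functions in the supremum norm. Minimization is nonexpansive in this norm, and averaging loses only the logarithm of the grid size.

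The second fact is Nemirovski's inequality [DGVW]: independent centered random vectors $Z_i\in\mathbb R^M$, with $M\ge3$, satisfy

$$
\mathbb E\Big\|\sum_iZ_i\Big\|_\infty^2\le\kappa\sum_i\mathbb E\|Z_i\|_\infty^2,\qquad\kappa=2e\ln M.\tag{6}
$$

**Discretization.** Put $\eta=\varepsilon/(8T\Lambda)$ and $M=\lceil1/\eta\rceil^d$. Choose sets $Y_t\subseteq X_t$ of at most $M$ points, and rounding maps $\pi_t:X_t\to Y_t$ that move points by at most $\eta$. For $W\in\mathbb R^{Y_t}$, define

$$
(\mathcal B_{h_t}W)(x)=\inf_{y\in X_t}\{f_t(x,y,h_t)+W(\pi_ty)\},\qquad x\in Y_{t-1}.
$$

This operator is finite-valued and 1-Lipschitz in $\ell_\infty$.

Set $\bar V_T=0$, $\bar Q_t=\mathcal B_{h_t}\bar V_t$ and $\bar V_{t-1}=\mathbb E[\bar Q_t\mid h_{t-1}]$. Backward induction gives

$$
|\bar V_t(\pi_ty,h_t)-V_t(y,h_t)|\le(T-t)\Lambda\eta\le\varepsilon/8.\tag{7}
$$

In particular, $\|\bar Q_t\|_\infty\le2$.

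**The estimator.** Put $\ell_0=\lceil\log_2(32/\varepsilon)\rceil$, $L=\ell_0+T$ and $K=\lceil36\kappa L\rceil$. At stage $t$ we use levels $\ell\le\ell_0+t$.

Set $\hat Q_t^0=0$ and $\hat V_T^\ell=0$. For $\ell\ge1$, set $\hat Q_t^\ell(h_t)=\mathcal B_{h_t}\hat V_t^\ell(h_t)$, where, for $t<T$,

$$
\hat V_t^\ell(h_t)=\sum_{j=1}^{\ell+1}\frac1{N_j}\sum_{i=1}^{N_j}
\big[\hat Q_{t+1}^j(h^{ij})-\hat Q_{t+1}^{j-1}(h^{ij})\big],
\qquad N_j=K4^{\ell+1-j}.\tag{8}
$$

The $h^{ij}$ are independent one-step extensions of $h_t$, and every recursive call uses fresh randomness.

**Error.** Write $\|Z\|_*=(\mathbb E\|Z\|_\infty^2)^{1/2}$, with the current history fixed. We claim that

$$
\|\hat Q_t^\ell-\bar Q_t\|_*\le2^{1-\ell}\quad(\ell\ge0),\qquad
\|\hat V_t^\ell-\bar V_t\|_*\le2^{1-\ell}\quad(\ell\ge1).
$$

The cases $\ell=0$ and $t=T$ are clear. For $\ell\ge1$, the second bound implies the first. Assume the claim at stage $t+1$.

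The expectation of (8) telescopes to $\mathbb E[\hat Q_{t+1}^{\ell+1}\mid h_t]$. Its distance from $\bar V_t$ is therefore at most $2^{-\ell}$.

Each bracket in (8) has $\|\cdot\|_*$-norm at most $2^{1-j}+2^{2-j}=6\cdot2^{-j}$. After centering, the norm is at most $12\cdot2^{-j}$. By (6),

$$
\|\hat V_t^\ell-\mathbb E\hat V_t^\ell\|_*^2
\le\kappa\sum_{j=1}^{\ell+1}\frac{144\cdot4^{-j}}{N_j}
=\frac{36\kappa(\ell+1)}K\,4^{-\ell}\le4^{-\ell}.
$$

Adding the two errors proves the claim.

Since $2^{1-\ell_0}\le\varepsilon/16$, Markov's inequality gives $\|\hat V_0^{\ell_0}-\bar V_0\|_\infty\le\varepsilon/4$ with probability at least $15/16$. In that event, (7) shows that $\hat V_0^{\ell_0}\circ\pi_0$ is uniformly within $3\varepsilon/8$ of $V_0$. Any $\varepsilon/4$-minimizer of $f_0+\hat V_0^{\ell_0}\circ\pi_0$ is then $\varepsilon$-optimal.

**Number of samples.** Let $n_t(\ell)$ be the number of oracle calls made by a level-$\ell$ estimator at stage $t$. Then $n_T(\ell)=n_t(0)=0$, and otherwise

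$$
n_t(\ell)=\sum_{j=1}^{\ell+1}N_j\big(1+n_{t+1}(j)+n_{t+1}(j-1)\big).
$$

If $1+n_{t+1}(j)\le A4^j$ for all $j\le\ell+1$, this sum is at most $5KLA4^\ell$. By induction, $1+n_t(\ell)\le(6KL)^{T-t}4^\ell$.

The total is thus at most $4096\,(6KL)^T/\varepsilon^2$. Since $KL=O(dL^2\log(T\Lambda/\varepsilon))$, this is the upper bound of Theorem 3. ∎

## 6. Sample complexity: the lower bound

We hide bits in the scenario tree by recursive secret sharing. The cost-to-go functions recover the bits, but a sampler learns nothing about a bit until it has seen many leaves.

### 6.1 A secret-sharing tree

Put $m=\lfloor d/(1800T^3)\rfloor\ge1$ and $n=8Tm$. Let $\mathbb F$ be a prime field of size $q\in[100T^2,200T^2]$. We use random linear codes, as in [C+].

**Lemma 8.** There are a subspace $W\subseteq\mathbb F^n$ and a vector $g\in\mathbb F^n$ such that:

1. the projection of $W$ onto any $m$ coordinates is surjective;
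2. every vector in $g+W$ has fewer than $4m=n/(2T)$ zero entries.

*Proof.* Take $g$ uniform, and let $W$ be the image of an independent uniform $n\times2m$ matrix. Property 1 fails only if some $m$ rows are linearly dependent. This has probability at most

$$
\binom nm q^mq^{-2m}\le(8eT/q)^m<1/2.
$$

Property 2 fails with probability at most

$$
q^{2m}\binom n{4m}q^{-4m}\le(4e^2T^2/q)^{2m}<1/2.\qquad∎
$$

Let $\rho$ be the smallest fraction of nonzero entries of a vector in $g+W$. Then $1-1/(2T)\le\rho\le1$, so $\rho^{T-1}\ge1/2$.

Label a complete $n$-ary tree from the root downwards. If a node has label $s\in\mathbb F$, draw the vector of its children's labels uniformly from $sg+W$, independently at each node.

**Lemma 9.** In a tree of height $k$, the joint law of the labels of any set of fewer than $(m+1)^k$ leaves does not depend on the root label.

*Proof.* For $k=0$ the set is empty. For $k\ge1$, call a child of the root *heavy* if its subtree contains at least $(m+1)^{k-1}$ of the chosen leaves. At most $m$ children are heavy. By Lemma 8, their labels are jointly uniform, whatever the root label.

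Given the children's labels, the subtrees are independent. By induction, the chosen leaves below any other child have a law that does not depend on that child's label. ∎

### 6.2 The instance

Put $\gamma=20\varepsilon\le1/4$, and choose $v\in\{0,1\}^n$ uniformly. Take a forest of trees of height $T-1$, with roots indexed by $(i,u)\in\{1,\dots,n\}\times U$ for a large finite set $U$.

Independently, give root $(i,u)$ the label $v_i$ with probability $1/2+\gamma$, and the label $1-v_i$ otherwise. Label each tree as above. Each labelled forest defines one instance, as follows.

The outcome $\xi_1$ is a uniform root, and $\xi_t$ is a uniform child of $\xi_{t-1}$. The last outcome also reveals the label of the leaf. Let $i_t$ be the index of $\xi_t$ among its siblings, with $i_1=i$ for root $(i,u)$.

The first decision $x_0=(x_{0,1},\dots,x_{0,n})$ is an $n$-tuple of probability vectors on $\mathbb F$. For $1\le t<T$, the decision $x_t=(x_{t,0},\dots,x_{t,n})$ lies in

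$$
X_t=\operatorname{conv}\{(\mathbf 1_s,\mathbf 1_{w_1},\dots,\mathbf 1_{w_n}):s\in\mathbb F,\ w\in sg+W\}.
$$

The set $X_T$ is a point. The dimension is at most $(n+1)q\le1800T^3m\le d$. The costs are

$$
f_0=0,\qquad f_t=\mathrm{TV}(x_{t,0},x_{t-1,i_t})\quad(1\le t<T),\qquad
f_T=\mathrm{TV}(\mathbf 1_{\text{leaf label}},x_{T-1,i_T}).
$$

The sets and cost functions are the same for all instances. Only the law of the process varies.

We claim that, if node $\xi_t$ has label $s$, then

$$
Q_t(x_{t-1},h_t)=\rho^{T-t}\big(1-x_{t-1,i_t}(s)\big).\tag{9}
$$

This is clear for $t=T$. Suppose it holds at stage $t+1$, and let $w$ be the vector of the children's labels. Then

$$
V_t(x_t,h_t)=\rho^{T-t-1}\frac1n\sum_{i=1}^n\big(1-x_{t,i}(w_i)\big).
$$

At the vertex of $X_t$ indexed by $(s',w')$, this equals $\rho^{T-t-1}$ times the fraction of nonzero entries of $w'-w$. For fixed $s'$, that difference ranges over $(s'-s)g+W$. So the minimum over $w'$ is 0 if $s'=s$, and $\rho^{T-t}$ otherwise.

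Since $V_t$ is affine, its minimum for a prescribed $x_{t,0}$ is $\rho^{T-t}(1-x_{t,0}(s))$. This function is 1-Lipschitz in total variation. Choosing $x_{t,0}=x_{t-1,i_t}$ is therefore optimal, which proves (9).

In particular, $0\le Q_t\le1$ and every $V_t$ is 1-Lipschitz in $\ell_\infty$, as required.

Let $p_i$ be the fraction of roots $(i,u)$ labelled $v_i$. If $U$ is large enough, then with probability at least $0.99$ all $p_i$ are at least $(1+\gamma)/2$. Define $\mathrm{loss}(x)=\frac1n\sum_i(1-x_i(v_i))$ for $x\in X_0$. On that event, (9) gives

$$
V_0(x)-\min V_0
=\frac{\rho^{T-1}}n\sum_i\big[p_i(1-x_i(v_i))-(1-p_i)x_i(1-v_i)\big]
\ge\frac\gamma2\,\mathrm{loss}(x).
$$

An $\varepsilon$-optimal decision then has loss at most $1/10$. Hence any algorithm that succeeds with probability $9/10$ on every instance satisfies

$$
\mathbb E\,\mathrm{loss}\le0.1+0.1+0.01<1/4.\tag{10}
$$

### 6.3 The information bound

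Suppose such an algorithm makes at most $N$ oracle calls. It sees at most $N$ leaf labels. The remaining parts of the oracle's answers are uniform indices, drawn independently of the labels.

We simulate the algorithm using $n$ coins, where coin $i$ shows $v_i$ with probability $1/2+\gamma$. Given $v$, the trees are independent. While fewer than $(m+1)^{T-1}$ distinct leaves of a tree have been read, Lemma 9 shows that the likelihood of the answers does not depend on its root label. This remains true when the leaves are selected adaptively. Those answers can thus be generated without knowing $v$, and the root label keeps its prior law.

When the $(m+1)^{T-1}$-th distinct leaf below root $(i,u)$ is requested, flip coin $i$ to determine the root label. Generate this and all later answers in that tree from their conditional law. The simulation is exact and uses at most

$$
N'=N/(m+1)^{T-1}
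$$

coin flips.

We finish with Assouad's argument. Let $\mathbb P_v$ be the law of the simulation, let $N_i$ count the flips of coin $i$, and let $v^{(i)}$ be $v$ with bit $i$ changed. The chain rule for relative entropy gives

$$
\mathrm{KL}(\mathbb P_v\,\|\,\mathbb P_{v^{(i)}})
=2\gamma\ln\frac{1+2\gamma}{1-2\gamma}\;\mathbb E_vN_i\le16\gamma^2\,\mathbb E_vN_i.
$$

The output satisfies $x_i(0)+x_i(1)\le1$, so

$$
\mathbb E_v[1-x_i(v_i)]+\mathbb E_{v^{(i)}}[1-x_i(1-v_i)]\ge1-\mathrm{TV}(\mathbb P_v,\mathbb P_{v^{(i)}}).
$$

Average over $v$ and $i$, and apply the inequalities of Pinsker and Jensen. Since $\sum_iN_i\le N'$,

$$
\mathbb E\,\mathrm{loss}\ge\frac12\Big(1-\sqrt{8\gamma^2N'/n}\Big).
$$

Together with (10), this forces $N'>n/(32\gamma^2)$. As $n\ge m+1>d/(1800T^3)$, we conclude that

$$
N\ \ge\ \frac{(m+1)^T}{12800\,\varepsilon^2}\ \ge\ \frac1{12800\,\varepsilon^2}\Big(\frac d{1800T^3}\Big)^T.
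$$

This completes the proof of Theorem 3. ∎
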